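\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Exact controllability of the Zakharov system]{Global exact controllability of the Zakharov system in arbitrarily small time from an arbitrary open set}
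\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Zakharov system on the torus of dimension $d\geq2$ with a single control, which enters the Schr\"odinger equation and is supported in an arbitrary nonempty open set. We prove that any two smooth states with compatible mean densities can be joined exactly, in any prescribed time, by a smooth control. There is no smallness assumption, no geometric control condition and no minimal time, although the density solves a wave equation on which the control does not act. The density is steered by the ponderomotive force of short, highly oscillatory pulses. The analysis rests on a stability estimate which loses no derivatives and is uniform in the frequency of the pulses.
\end{abstract}

\maketitle

\section{Introduction}

The Zakharov system with a source term
\begin{equation}\label{zak}
\begin{aligned}
i\partial_tE+\Delta E&=nE+f,\\
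\partial_{tt}n-\Delta n&=\Delta|E|^2
\end{aligned}
\end{equation}
couples the complex envelope $E$ of the electric field in a plasma to the real fluctuation $n$ of the ion density \cite{Zak}. Its Cauchy problem with $f=0$ is treated in \cite{OT} on the whole space and in \cite{Bou,Kis} on tori, where solutions may blow up \cite{KM}. We regard $f$ as a control supported in an open subset $\omega$ of $\T^d=(\mathbb R/2\pi\Z)^d$, and we ask which states can be reached in a given time.

For the two \emph{linear equations} behind \eqref{zak} the answers are classical, and they are opposite. The Schr\"odinger equation on $\T^d$ is exactly controllable from every nonempty open set in every positive time \cite{Jaf,AM}. The wave equation essentially requires every ray to meet $\omega$ before the final time, which is the geometric control condition \cite{BLR}. Coupled wave equations with fewer controls than components have been studied under conditions of the same kind, see \cite{AL,DLL} and, for nonlinear couplings in one dimension, \cite{Zha}.

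Much is also known for the \emph{nonlinear Schr\"odinger equation}, the subsonic limit of \eqref{zak}. Large states were controlled in a time depending on their size in \cite{DGL,Lau}. For bilinear controls, results in small time were obtained in \cite{CXZ,DN,BCP,Ner}, among others. Small-time global controllability on the torus with a localized internal control was obtained very recently in \cite{NLS}. These results concern a single equation with infinite speed of propagation.

For the Zakharov system itself we know of no controllability result, even for small data. Three obstacles are in the way. In the linearization at zero the density does not feel the control at all. Sound waves travel at speed one, and those on trapped rays never visit $\omega$. Finally, the coupling loses a derivative, and the large, rapidly oscillating fields which one needs in small time can amplify sound waves resonantly.

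In this work we show that, for $d\geq2$, none of these obstacles restricts the reachable set. \emph{For every nonempty open set $\omega$ and every $T>0$, any smooth state can be steered exactly to any other smooth state in time $T$ by a control $f\in C_c^\infty((0,T)\times\omega)$, provided only that the mean of $n$ can be interpolated by an affine function of time.} This last condition is necessary. The precise statement is Theorem~\ref{thm:main}.

The mechanism is the following. A pulse with wave vector $k$ and amplitude $|k|^{1/2}$ is emitted in $\omega$, crosses the torus in time $O(1/|k|)$ and is absorbed in $\omega$. It leaves behind a jump of $\partial_tn$ of order one. Such pulses produce all Fourier modes of $\partial_t n$ outside finitely many lines (Section~\ref{sec:pulse}). The remaining modes and the field $E$ are reached indirectly. This is first done approximately, for large states (Section~\ref{sec:app}), and then exactly, near one particular solution (Section~\ref{sec:exact}).

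Several techniques are borrowed. The use of a time derivative as an additional unknown, in order to avoid the loss of derivative, is due to Ozawa and Tsutsumi \cite{OT}. It was used on the torus in \cite{HS}, and by Baumstark and Schratz \cite{BS} with a scaling that makes the estimates uniform in a singular parameter. In Section~\ref{sec:app} we generate phases by the saturation argument of Duca and Nersesyan \cite{DN}, which goes back to \cite{AS}, and we pass from phases to diffeomorphisms as Beauchard and Pozzoli do \cite{BP}, see also \cite{BCP}. Section~\ref{sec:exact} combines Coron's return method \cite{Cor}, an algebraic solution of the linearized system in the spirit of \cite{CL}, and an iteration of Nash--Moser type. Everything that we need from these methods is proved below.

Throughout, $d\geq2$, all Sobolev indices are integers, and $r_0>d/2$ is fixed. The norms of $H^r$ and $W^{r,\infty}$ are written $\|\cdot\|_r$ and $\|\cdot\|_{r,\infty}$. We use the standard inequalities $\|u\|_{L^\infty}\lesssim\|u\|_{r_0}$ and
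\begin{equation}\label{bil}
\begin{aligned}
\|uv\|_r&\lesssim\|u\|_{L^\infty}\|v\|_r+\|u\|_r\|v\|_{L^\infty},\\
\|uv\|_r&\lesssim\|u\|_{L^\infty}\|v\|_r+\|u\|_{r,\infty}\|v\|_0 .
\end{aligned}
\end{equation}
Their constants are uniform over all tori of period at least $2\pi$.

\section{Reformulation of the system}

By \eqref{zak} the spatial mean of $n$ is an affine function $c_0+c_1t$. We subtract it from $n$ and multiply $E$ and $f$ by $\e^{i(c_0t+c_1t^2/2)}$. This leaves \eqref{zak} unchanged, so we may assume that the mean vanishes. Let $\X$ be the space of smooth states $U=(E,n,m)$ in which $n$ and $m$ are real with mean zero, and put
\[
|U|_r=\|E\|_{r+2}+\|n\|_{r+1}+\|m\|_r .
\]
With $m=\partial_tn$ the system reads
\begin{equation}\label{sys}
\partial_tU=\F(U)-(if,0,0),\qquad \F(U)=\big(i\Delta E-inE,\ m,\ \Delta n+\Delta|E|^2\big).
\end{equation}

\begin{defn}[Trajectories]
A \emph{control} on a compact interval $I$ is a smooth function on $I\times\T^d$ with compact support in $I\times\omega$ which vanishes to infinite order at the end points of $I$. A \emph{trajectory} is a smooth solution of \eqref{sys} with such a control. The \emph{residual} of a continuous, piecewise smooth function $\wt U$ with control $f$ is $\Res=\partial_t\wt U-\F(\wt U)+(if,0,0)$.
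\end{defn}

Two trajectories with matching end states concatenate to a trajectory, because the equation determines all time derivatives at the junction. The system is also reversible. If $U(t)$ is a trajectory with control $f(t)$, then
\begin{equation}\label{rev}
\mathcal SU(-t),\qquad\text{where }\mathcal S(E,n,m)=(\overline E,n,-m),
\end{equation}
is a trajectory with control $\overline{f(-t)}$.

We shall meet fields of size $h^{-1/2}$ and frequency $h^{-1}$ which last for a time of order $h\in(0,1]$. The rescaled function $(s,y)\mapsto(h^{1/2}E,\,hn,\,h^2m)(hs,hy)$ lives on the torus of period $2\pi/h$. With $f$ rescaled by $h^{3/2}$, it solves
\begin{equation}\label{sysh}
\partial_sU=\big(ih^{-1}\Delta E-inE-if,\ m,\ \Delta n+\Delta|E|^2\big).
\end{equation}
For $h=1$ this is \eqref{sys}. In the next lemma all norms and residuals refer to \eqref{sysh}.

\begin{lem}[Stability]\label{lem:stab}
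Let $\wt U=(\wt E,\wt n,\wt m)$ have residual $\Res$ on $[0,S]$ for a smooth $f$, and let $U^0$ be a smooth state. Set
\begin{align*}
B_r&=1+\sup_s\|(\wt E,\wt n)\|_{r+2,\infty}+h\int_0^S\|\partial_s(\wt E,\wt n)\|_{r,\infty}\dd s,\\
\varepsilon_r&=|U^0-\wt U(0)|_r+\int_0^S|\Res|_r\dd s .
\end{align*}
For every $B$ there are constants $\varepsilon_\ast>0$ and $C_r$, independent of $h$ and $f$, with the following property. If $S+B_{r_0}\leq B$ and $\varepsilon_{r_0}\leq\varepsilon_\ast$, then \eqref{sysh} has a unique smooth solution on $[0,S]$ with $U(0)=U^0$, and
\[
\sup_s|U-\wt U|_r\leq C_r(\varepsilon_r+B_r\varepsilon_{r_0})\qquad\text{for all }r\geq r_0 .
\]
\end{lem}

\begin{proof}
Write $U-\wt U=(e,\nu,\mu)$, $G=\wt ne+\nu\wt E+\nu e$ and $H=2\re(\overline{\wt E}e)+|e|^2$. Then
\[
\partial_se=ih^{-1}\Delta e-iG-\Res_1,\qquad\partial_s\nu=\mu-\Res_2,\qquad\partial_s\mu=\Delta\nu+\Delta H-\Res_3 .
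\]
We introduce the additional unknown $F=\Delta e-hG$. Up to the residual it is a scaled time derivative, since $h\partial_se=iF-h\Res_1$. It satisfies
\begin{align*}
\partial_sF&=ih^{-1}\Delta F-\Delta\Res_1-h\partial_sG,\\
h\partial_sG&=(\wt n+\nu)(iF-h\Res_1)+he\,\partial_s\wt n+h\nu\,\partial_s\wt E+h(\mu-\Res_2)(\wt E+e).
\end{align*}
Let $Z_r=\|e\|_r+\|F\|_r+\|\nu\|_{r+1}+\|\mu\|_r$ and suppose that $Z_{r_0}\leq1$. By \eqref{bil} we have $\|G\|_r\lesssim Z_r+B_rZ_{r_0}$. The elliptic equation $\Delta e=F+hG$ then returns two derivatives of $e$:
\begin{equation}\label{ell}
|U-\wt U|_r+\|H\|_{r+2}\lesssim Z_r+B_rZ_{r_0}.
\end{equation}
Likewise $Z_r(0)\lesssim\varepsilon_r+B_r\varepsilon_{r_0}$. Put $\beta_r=B_r+h\|\partial_s(\wt E,\wt n)\|_{r,\infty}$, so that $\int_0^S\beta_r\lesssim B_r$. The Schr\"odinger group is unitary on $H^r$, and the wave group is bounded on $H^{r+1}\times H^r$ for $s\leq S$. Duhamel's formula, \eqref{bil} and \eqref{ell} therefore give
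\[
Z_r(s)\lesssim Z_r(0)+\int_0^s\Big(\big(\beta_{r_0}+|\Res|_{r_0}\big)Z_r+\beta_rZ_{r_0}+B_r|\Res|_{r_0}+|\Res|_r\Big)\dd s' .
\]
For $r=r_0$, Gronwall's lemma yields $Z_{r_0}\lesssim\varepsilon_{r_0}$. If $\varepsilon_\ast$ is small, the assumption $Z_{r_0}\leq1$ thus persists on $[0,S]$. A second application gives $Z_r\lesssim\varepsilon_r+B_r\varepsilon_{r_0}$, and \eqref{ell} gives the asserted bound.

The same computation applies when a Fourier truncation is applied to $G$, $H$, $\Res$ and the initial difference. The truncated solutions are thus bounded in every Sobolev space, and compactness yields a solution $U$. It is smooth in time by \eqref{sysh}. Uniqueness is the case $\varepsilon_r=0$ of the estimate.
\end{proof}

With $h=1$ and constant $\wt U$ the lemma gives local existence. With $h=1$ and a trajectory $\wt U$ it gives continuous dependence on the initial state. For small $h$ we use it in the following form, stated in the original variables.

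\begin{lem}\label{lem:semi}
Let $M>d$. Let $\wt U$ depend on $h$ and be defined on an interval of length $O(h)$. Suppose that for all $\alpha$ and $l=0,1$,
\[
\big|(h^2\partial_t)^l(h\partial_x)^\alpha(h^{1/2}\wt E,h\wt n)\big|\leq C_\alpha,\qquad|(h\partial_x)^\alpha\Res|\leq C_\alpha h^M .
\]
Then for small $h$ the solution $U$ of \eqref{sys} with the same control and initial state exists on this interval, and $|U-\wt U|_r\lesssim h^{M-r-3}$ for all $r\geq r_0$.
\end{lem}

\begin{proof}
After rescaling we have $B_r\lesssim1$ and $\varepsilon_r\lesssim h^{M-d/2}$. Scaling back costs at most a factor $h^{d/2-r-3}$.
\end{proof}

\section{Construction of the oscillatory pulses}\label{sec:pulse}

\subsection{Directions of propagation and notation}
Fix $b\in C_c^\infty(\omega)$ with $b\geq0$ and mean $\hat b(0)=1$. Choose $Q\geq1$ such that $\sum_{|\xi|>Q}|\hat b(\xi)|\leq\frac12$. Let $\mathbb R\xi^1,\dots,\mathbb R\xi^J$ be the distinct lines spanned by the vectors $\xi\in\Z^d$ with $0<|\xi|\leq Q$. Note that $J\geq2$.

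\begin{defn}[Good and bad frequencies]
A frequency $\xi\in\Z^d\setminus\{0\}$ is \emph{bad} if it lies on one of these lines, and \emph{good} otherwise. A smooth real function is \emph{good} if its spectrum consists of good frequencies. We denote by $\Pi_\ell$ the projection onto the nonzero frequencies on $\mathbb R\xi^\ell$, and we set $\Pi=\sum_\ell\Pi_\ell$.
\end{defn}

Each good frequency is orthogonal to a direction in which all orbits are closed and meet $\omega$.

\begin{lem}\label{lem:dir}
For every good $\xi$ there are $\theta\in\Z^d$, a smooth real function $b_\theta$, and real linear operators $\A,R$ on $C^\infty(\T^d)$ such that
\[
\theta\cdot\xi=0,\quad1\leq|\theta|\lesssim|\xi|,\quad\supp b_\theta\subset\supp b,\quad\A1=1,\quad\theta\cdot\nabla RF=F-b_\theta\A F .
\]
For each $r$, the norm of $b_\theta$ in $W^{r,\infty}$ and the norms of $\A$ and $R$ on $W^{r,\infty}$ are bounded independently of $\xi$.
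\end{lem}

\begin{proof}
Let $\theta=\sum_{j<l}c_{jl}(\xi_je_l-\xi_le_j)$, where the $e_j$ are the coordinate vectors. Then $\theta\cdot\xi=0$. As $\xi$ is parallel to no $\xi^\ell$, the product $\prod_\ell\theta\cdot\xi^\ell$ is a nonzero polynomial of degree $J$ in the $c_{jl}$. We choose $c_{jl}\in\{0,\dots,J\}$ such that it does not vanish. Define
\[
\A F(x)=\frac1{2\pi}\int_0^{2\pi}F(x+s\theta)\dd s,\qquad\A'F(x)=\frac1{2\pi}\int_0^{2\pi}s\,F(x+s\theta)\dd s .
\]
Both operators commute with derivatives and are bounded on $L^\infty$ uniformly in $\theta$, and $\theta\cdot\nabla\A'F=F-\A F$. The operator $\A$ keeps only the frequencies orthogonal to $\theta$, so $\A b\geq\frac12$ by the choice of $Q$. Put $b_\theta=b/\A b$. Since $\A$ commutes with multiplication by functions that are constant along $\theta$, we have $\A(F-b_\theta\A F)=0$. Hence $RF=\A'(F-b_\theta\A F)$ has the required properties.
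\end{proof}

\begin{defn}[Size of amplitudes]
Let $N\geq1$ and let $\lambda\geq N^4$ be an integer. In this section and in Section~\ref{sec:exact} we write $u=O(\delta)$ if
\[
|\partial_t^l\partial_x^\alpha u|\leq C_{l,\alpha}\,\delta\,\lambda^lN^{|\alpha|}\qquad\text{for all }l,\alpha .
\]
The constants in a conclusion may depend on those in the hypotheses, on $d$ and $b$, and on the number of iterations performed. They do not depend on $N$, $\lambda$, $\delta$ or the number of pulses.
\end{defn}

By the Leibniz rule, $O(\delta)O(\delta')=O(\delta\delta')$. On an interval of length $\tau\gtrsim1/\lambda$, the time primitive of a function of size $O(\delta)$ has size $O(\tau\delta)$.

\subsection{A single pulse}
Let $\xi$ be good, $c\in\mathbb C$ and $t_\ast\in\mathbb R$. Take $\theta$ and $R$ from Lemma~\ref{lem:dir} and set
\[
k=\lambda\theta,\qquad\Theta=k\cdot x-|k|^2t,\qquad\psi=R1,\qquad\sigma=2\lambda(t-t_\ast)-\psi(x).
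\]
Fix a real $\chi\in C_c^\infty((-1,1))$ with $\int\chi^2=1$. The \emph{pulse} with parameters $(\xi,c,t_\ast)$ is $A\e^{i\Theta}$, where
\begin{equation}\label{pulse}
A=(2\lambda)^{1/2}\chi(\sigma)a(x),\qquad a(x)=(|c|/2)^{1/2}\big(1+\e^{i(\xi\cdot x+\arg c)}\big).
\end{equation}
It is supported in the region $|\sigma|\leq1$. This region lies in the \emph{window} $|t-t_\ast|\leq C_0/\lambda$, with $C_0\geq1$ independent of $\xi$. Moreover,
\begin{equation}\label{flu}
\int_{\mathbb R}|A|^2\dd t=|a|^2=|c|+\re\big(c\,\e^{i\xi\cdot x}\big).
\end{equation}

Since $\theta\cdot\nabla\psi=1-b_\theta$, the transport operator $\mathcal T=\partial_t+2k\cdot\nabla$ equals $2\lambda(b_\theta\partial_\sigma+\theta\cdot\nabla)$ in the coordinates $(\sigma,x)$. Let $\mathcal K=(2\lambda)^{-1}R$, where $R$ acts in $x$ at fixed $\sigma$. Then $\mathcal K$ preserves the support condition $|\sigma|\leq1$, and
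\begin{equation}\label{TK}
\mathcal TA=2\lambda b_\theta\partial_\sigma A,\qquad(\mathcal T\mathcal K-1)F=b_\theta(\partial_\sigma R-\A)F .
\end{equation}
Both expressions are supported over $\supp b$. The derivatives of $\psi$ are uniformly bounded, so $F=O(\delta)$ means that $|\partial_\sigma^l\partial_x^\alpha F|\lesssim\delta N^{|\alpha|}$ in the new coordinates. In that case $\mathcal KF=O(\delta/\lambda)$ and $(\mathcal T\mathcal K-1)F=O(\delta)$.

\subsection{Correctors for a train of pulses}
Consider $L\geq1$ pulses whose windows are disjoint and lie in the interior of an interval $I=[t_0,t_1]$ of length $\tau$. On each window, the symbols $A,k,\Theta,\mathcal T,\mathcal K$ refer to the pulse of that window. The total intensity $\I$ is $|A|^2$ on the windows and zero elsewhere. We assume that all pulses satisfy $|\xi|\lesssim N^2$ and $a=O(\gamma^{1/2})$, and that
\begin{equation}\label{par}
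\gamma LN^2\lesssim1,\qquad\tau N^2\lesssim1 .
\end{equation}
We set $\kappa=(\lambda\gamma)^{1/2}$. Then $A=O(\kappa)$, $\kappa\lesssim\lambda^{1/2}$ and $\lambda\leq|k|\lesssim\lambda^{3/2}$.

The next lemma shows that the pulses act like a source $\Delta\I$ in the wave equation.

\begin{lem}\label{lem:train}
Let $f^0$ be a control on $I$. Let $V:I\to\X$ satisfy $V=O(1)$ and, for some $\eta\lesssim1$,
\begin{equation}\label{hyp}
V(t)-V(t_0)-\int_{t_0}^t\big(\F(V)+(-if^0,0,\Delta\I)\big)\dd t'=O(\eta).
\end{equation}
Put $\eta'=\eta+\gamma LN^2\lambda^{-1/2}$ and $\varrho=\tau N^2+\lambda^{-1/2}$. For every $p\geq1$ there are a control $f=f^0+f_1\e^{i\Theta}$ and a function $\wt U$ of the form
\[
\wt E=\sum_{|j|\leq2^p}E_j\e^{ij\Theta},\qquad\wt n=\sum_{|j|\leq2^p}n_j\e^{ij\Theta},\qquad\wt m=m_0+\partial_t(\wt n-n_0),
\]
with $n_{-j}=\overline{n_j}$ and the following properties.
\begin{enumerate}
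\item $U_0=(E_0,n_0,m_0)$ takes values in $\X$, $U_0(t_0)=V(t_0)$ and $U_0-V=O(\eta')$.
\item $f_1$ and all $E_j,n_j$ with $j\neq0$ are supported in the windows. They satisfy $E_j,n_j=O(\kappa)$ and $f_1=O(\lambda\kappa)$, and $f_1$ is supported over $\supp b$.
\item The residual of $\wt U$ has the form $\sum_{|j|\leq2^{p+1}}O(\lambda^6\varrho^p)\,\e^{ij\Theta}$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $(nE)_j$ and $(|E|^2)_j$ for the coefficients of $\e^{ij\Theta}$ in the products. Inserting the ansatz into \eqref{sys} and comparing coefficients leads to the fixed point problem
\begin{align}
U_0(t)&=V(t_0)+\int_{t_0}^t\Big(\F(U_0)+\Big(-if^0-i\sum_{j\neq0}n_{-j}E_j,\ 0,\ \Delta\sum_{j\neq0}|E_j|^2\Big)\Big)\dd t',\label{fp0}\\
E_1&=A+i\mathcal K\big(\Delta E_1-(nE)_1\big),\label{fp1}\\
E_j&=\frac{(i\partial_t+2ijk\cdot\nabla+\Delta)E_j-(nE)_j}{(j^2-j)|k|^2},\qquad j\neq0,1,\label{fp2}\\
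n_j&=\frac{(\partial_t^2-2ij|k|^2\partial_t)n_j-(\nabla+ijk)^2\big(n_j+(|E|^2)_j\big)}{j^2|k|^4},\qquad j\neq0.\label{fp3}
\end{align}
Here \eqref{fp0}, \eqref{fp2} and \eqref{fp3} are equivalent to the corresponding coefficient equations. The equation for $E_1$ is $i\mathcal TE_1+G=f_1$ with $G=\Delta E_1-(nE)_1$. It follows from \eqref{fp1} if we define
\begin{equation}\label{f1}
f_1=i\mathcal TA-(\mathcal T\mathcal K-1)G .
\end{equation}

We iterate the right-hand sides, starting from $U_0=V$, $E_1=A$ and all other coefficients zero. Each iteration preserves the supports, the reality conditions and the mean values, and it at most doubles the largest index $|j|$. Put $X=U_0-V$, and let $Y$ collect $E_1-A$ and all other coefficients with $j\neq0$.

\emph{Size of the iterates.} Suppose that $X=O(\eta')$ and $Y=O(\kappa\lambda^{-1/2})$. For $j\neq0$ the products $(nE)_j$ and $(|E|^2)_j$ have size $O(\kappa(1+\kappa))=O(\kappa\lambda^{1/2})$. In \eqref{fp1}--\eqref{fp3} they are multiplied by operators which gain at least a factor $\lambda^{-1}$. The linear operators in these three equations gain $N^2/\lambda$, $N/\lambda$ and $1/\lambda$, respectively, and all these factors are at most $\lambda^{-1/2}$. Hence the new $Y$ is again $O(\kappa\lambda^{-1/2})$. In \eqref{fp0} we have $\F(U_0)-\F(V)=O(N^2\eta')$, and
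\[
\sum_{j\neq0}n_{-j}E_j=O(\kappa^2\lambda^{-1/2}),\qquad\sum_{j\neq0}|E_j|^2-\I=O(\kappa^2\lambda^{-1/2}).
\]
These two sums are supported in the windows, whose total length is $2C_0L/\lambda$. By \eqref{hyp} the new $X$ has size $O(\eta+\tau N^2\eta'+\gamma LN^2\lambda^{-1/2})=O(\eta')$.

\emph{Differences.} Let two iterates differ by $O(\delta)$ in $X$ and by $O(\kappa\lambda^{-1/2}\delta)$ in $Y$. For $j\neq0$ the products then differ by $O(\kappa\delta)$. The same estimates show that the next iterates differ by
\[
O\big((\tau N^2+\gamma LN^2\lambda^{-1/2})\delta\big)=O(\varrho\delta)\quad\text{in }X,\qquad O(\kappa\lambda^{-1}\delta)=O(\kappa\lambda^{-1/2}\varrho\delta)\quad\text{in }Y .
\]
The first two iterates satisfy this hypothesis with $\delta=1$. Therefore the $p$-th iterate solves \eqref{fp0}--\eqref{fp3} up to errors of size $O(\varrho^p)$.

We take this iterate and define $f_1$ by \eqref{f1}. The coefficients of the residual arise from the errors by applying, up to constant factors, $\partial_t$, $\mathcal T$, $|k|^2$ or $|k|^4$. This gives (3). The assertions on $f_1$ follow from \eqref{TK}.
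\end{proof}

\section{Approximate controllability for large states}\label{sec:app}

\begin{defn}
For $U,U'\in\X$ we write $U\reach U'$ if for all $r$ and all $\varepsilon>0$ there is a trajectory of duration at most $\varepsilon$ which starts at $U$ and ends within distance $\varepsilon$ of $U'$ in the norm $|\cdot|_r$.
\end{defn}

The set of all $U'$ with $U\reach U'$ is closed in $C^\infty$. By continuous dependence the relation is transitive, and for the same reason the following rule holds.
\begin{itemize}
\item[(R)] Suppose that $U\reach U_h$, that the uncontrolled flow takes $U_h$ to $U_h'$ in time $h$, that $U_h'\reach U_h''$, and that $U_h''\to U'$ in $C^\infty$ as $h\to0$. Then $U\reach U'$.
\end{itemize}
In this section $O(\cdot)$ refers to all spatial $C^r$ norms, with constants that depend on the states involved but not on $h$.

\subsection{Short uncontrolled evolutions}
Let $\phi^0$ be smooth and real with $\sup_x|D^2\phi^0|<\frac12$ in operator norm. The maps $\Phi_s(x)=x+2s\nabla\phi^0(x)$ are then diffeomorphisms for $0\leq s\leq1$. Hence
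\[
\partial_s\phi+|\nabla\phi|^2=0,\qquad\phi(0)=\phi^0
\]
has a smooth solution on $[0,1]$, and $\nabla\phi(s,\Phi_s(x))=\nabla\phi^0(x)$. The transport equation $\partial_sa+2\nabla\phi\cdot\nabla a+a\Delta\phi=0$ has the time-one map $\mathcal M_{\phi^0}$ given by
\[
(\mathcal M_{\phi^0}a)(\Phi_1(x))=\det(D\Phi_1(x))^{-1/2}a(x).
\]

\begin{lem}\label{lem:free}
Let $(E,n,m)\in\X$. Let $W$ be smooth and real with mean zero, and let $a^\sharp$ be smooth. For small $h$ the uncontrolled flow for time $h$ is defined on the following states and acts as indicated:
\begin{align}
(E,\ n,\ m+W/h)&\mapsto(E,\ n+W,\ m+W/h)+O(h),\label{A1}\\
(E,\ n+W/h,\ m)&\mapsto(\e^{-iW}E,\ n+W/h,\ m+\Delta W)+O(h),\label{A2}\\
(h^{-1/2}a^\sharp,\ n,\ m)&\mapsto\big(h^{-1/2}(a^\sharp+O(h)),\ n+O(h),\ m+\Delta|a^\sharp|^2+O(h)\big),\label{A3}\\
(E\e^{i\phi^0/h},\ n,\ m)&\mapsto\big((\mathcal M_{\phi^0}E+O(h))\e^{i\phi(1)/h},\ n+O(h),\ m+O(h)\big).\label{A4}
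\end{align}
In \eqref{A4}, $\phi^0$ may depend on $h$ if it is bounded in $C^\infty$ and $\sup_x|D^2\phi^0|$ stays away from $\frac12$.
\end{lem}

\begin{proof}
In all four cases the initial state is $(a^0\e^{i\phi^0/h},n^0,m^0)$ with $h^{1/2}a^0,\,hn^0,\,hm^0=O(1)$, where $\phi^0=0$ in the first three. Put $s=t/h$ and write the solution as $(a\e^{i\phi/h},n,m)$. The system becomes
\begin{equation}\label{amp}
\partial_sa+2\nabla\phi\cdot\nabla a+a\Delta\phi=ih\Delta a-ihna,\qquad\partial_sn=hm,\qquad\partial_sm=h\Delta(n+|a|^2).
\end{equation}
For $(u,v,w)=(h^{1/2}a,hn,hm)$ this reads
\[
\partial_su+2\nabla\phi\cdot\nabla u+u\Delta\phi+ivu=ih\Delta u,\qquad\partial_sv=hw,\qquad\partial_sw=h\Delta(v+|u|^2).
\]
We solve by a formal power series in $h$, regarding the initial values and $\phi$ as parameters. At each order the coefficients of $v$ and $w$ are integrals of earlier coefficients, and the coefficient of $u$ solves a linear transport equation. All coefficients are therefore $O(1)$. A truncation of high order satisfies the hypotheses of Lemma~\ref{lem:semi} with $M$ as large as we like. Multiplication by $\e^{-i\phi/h}$ costs only a factor $h^{-r}$ in $H^r$. Hence the exact solution exists for $0\leq s\leq1$ and satisfies $u,v,w=O(1)$.

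If $a^0=O(1)$, then $a=O(1)$ by the energy estimate for the first equation in \eqref{amp}, since $hn=O(1)$ and $ih\Delta$ is skew-adjoint. Integrating the other two equations gives first $n-n^0=O(1)$, then $m-m^0=O(1)$, and then
\[
n(s)=n^0+shm^0+O(h),\qquad\partial_sm=h\Delta n^0+\Delta|u|^2+O(h).
\]
In particular $hn=hn^0+O(h)$. We insert this into the equation for $a$, or for $u$ in the case \eqref{A3}, and obtain the four formulas.
\end{proof}

\subsection{Control of the good frequencies}

\begin{lem}\label{lem:good}
Let $U=(E,n,m)\in\X$ and let $W$ be good. Then
\[
U\reach(E,n,m+W),\qquad U\reach(E,n+W,m),\qquad U\reach(\e^{iW}E,n,m).
\]
\end{lem}

\begin{proof}
By transitivity and closedness it suffices to prove the first relation for $W=\Delta\re(c\,\e^{i\xi\cdot x})$ with good $\xi$. We apply Lemma~\ref{lem:train} with $N=L=\gamma=1$, $f^0=0$, $\tau=4C_0/\lambda$ and one pulse with parameters $(\xi,c,\tau/2)$. The function
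\[
V(t)=U+\Big(0,\ 0,\ \Delta\int_0^t\I\dd t'\Big)
\]
satisfies \eqref{hyp} with $\eta=1/\lambda$, and $V(\tau)=U+(0,0,W)$ by \eqref{flu}. Here $\eta',\varrho\lesssim\lambda^{-1/2}$ and $|k|\lesssim\lambda$. For large $p$, the function $\wt U$ thus satisfies the hypotheses of Lemma~\ref{lem:semi} with $h=1/\lambda$ and any given $M$. The exact solution ends at $V(\tau)+O(\lambda^{-1/2})$, and we let $\lambda\to\infty$.

For the second relation we use (R): add $W/h$ to $m$, apply \eqref{A1}, and subtract $W/h$. For the third we add $W/h$ to $n$, apply \eqref{A2}, subtract $(0,W/h,\Delta W)$, and finally replace $W$ by $-W$.
\end{proof}

\subsection{Control of $E$}

\begin{lem}\label{lem:phase}
We have $(E,n,m)\reach(\e^{i\phi}E,n,m)$ for every state and every smooth real $\phi$.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the set of all $\phi$ for which this holds for every state. It is closed under addition and under limits in $C^\infty$, and it contains $2\pi\Z$ and all good functions. Let $W$ be good and take $\phi^0=h^{1/2}W$ in \eqref{A4}. Then
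\[
\phi(1)=h^{1/2}W-h|\nabla W|^2+O(h^{3/2}),\qquad\mathcal M_{\phi^0}E=E+O(h^{1/2}).
\]
We multiply $E$ by $\e^{iW/h^{1/2}}$ before the evolution and by $\e^{-iW/h^{1/2}}$ after it. By (R) we get $-|\nabla W|^2\in\mathcal P$.

The choice $W=c\cos(\xi\cdot x)$ with good $\xi$ shows that $\mathcal P$ contains all negative constants, and hence all constants. Now let $\xi$ be bad. Since $d\geq2$, there is $\zeta\in\Z^d$ such that $\zeta$, $\zeta+\xi$ and $2\zeta+\xi$ are good and $\zeta\cdot(\zeta+\xi)\neq0$. For $W=\cos(\zeta\cdot x)+c\cos((\zeta+\xi)\cdot x+\vartheta)$ we find
\[
|\nabla W|^2=c\,\zeta\cdot(\zeta+\xi)\cos(\xi\cdot x+\vartheta)+\text{a constant}+\text{a good function}.
\]
The real numbers $c$ and $\vartheta$ are arbitrary. So $\mathcal P$ contains all real trigonometric polynomials, and these are dense.
\end{proof}

\begin{lem}\label{lem:E}
We have $(E,n,m)\reach(E+w,n,m)$ for every state and every smooth complex $w$.
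\end{lem}

\begin{proof}
First let $w\in C_c^\infty(\omega)$. Take a smooth $\zeta$ which equals $0$ near $0$ and $1$ near $1$. On $[0,\tau]$ the function $(E+\zeta(t/\tau)w,n,m)$ with the control $i\tau^{-1}\zeta'(t/\tau)w$ has a residual which is bounded uniformly in $\tau$. Lemma~\ref{lem:stab} with $h=1$ gives the assertion as $\tau\to0$.

Next, \eqref{A4}, Lemma~\ref{lem:phase} and (R) give $(E,n,m)\reach(\mathcal M_{\phi^0}E,n,m)$ whenever $\sup|D^2\phi^0|<\frac12$. If $\sup|D^2\phi^0|<\frac14$, then $\sup|D^2\phi(1)|<\frac12$, and $y\mapsto y-2\nabla\phi(1,y)$ is the inverse of $\Phi_1$. In that case $\mathcal M_{\phi^0}^{-1}=\mathcal M_{-\phi(1)}$ is available as well. We can therefore apply to $E$ every element $\mathcal M$ of the group generated by these operators. For $w\in C_c^\infty(\omega)$ it follows that we can pass from $E$ to
\[
\mathcal M^{-1}(\mathcal ME+w)=E+\mathcal M^{-1}w .
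\]
The function $\mathcal M^{-1}w$ is an arbitrary element of $C_c^\infty(\Phi^{-1}(\omega))$, where $\Phi$ is the diffeomorphism underlying $\mathcal M$. The group of these diffeomorphisms has open orbits, because $\nabla\phi^0(x)$ can be any small vector. As $\T^d$ is connected, the group is transitive. Hence the sets $\Phi^{-1}(\omega)$ cover $\T^d$, and a partition of unity finishes the proof.
\end{proof}

\subsection{Control of the full state}

\begin{prop}\label{prop:app}
We have $U\reach U'$ for all $U,U'\in\X$.
\end{prop}

\begin{proof}
Let $W$ be smooth and real with mean zero, and put $a^\sharp=(C+\Delta^{-1}W)^{1/2}$ with a large constant $C$. By Lemma~\ref{lem:E} we can replace $E$ by $h^{-1/2}a^\sharp$, apply \eqref{A3}, and restore $E$. Thus $(E,n,m)\reach(E,n,m+W)$. As in Lemma~\ref{lem:good}, formula \eqref{A1} now gives $(E,n,m)\reach(E,n+W,m)$. Together with Lemma~\ref{lem:E} this proves the assertion.
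\end{proof}

\section{Construction of an exact control near a reference solution}\label{sec:exact}

The controls of Section~\ref{sec:app} grow without any useful bound as the error tends to zero. To remove the error altogether we need operations whose cost is polynomial in the frequency. These exist near a suitable solution.

\subsection{The reference solution and the linearized system}
Fix a good frequency $q$. Let $b_1,b_2$ be smooth real $2\pi$-periodic functions of $q\cdot x$ with mean one and disjoint supports. Let $E^\circ$ be smooth and positive, equal to $1$ near $\supp b_1$ and to $2$ near $\supp b_2$. We denote by $U^\ast=(E^\ast,n^\ast,m^\ast)$ the uncontrolled solution with
\[
U^\ast(0)=(E^\circ,0,0)=\mathcal SU^\ast(0).
\]
It exists for small $|t|$, and $|E^\ast|$ is bounded from below there. Near $\supp b_1\cup\supp b_2$ we have $\F(U^\ast(0))=0$. Since $\F$ is local, repeated differentiation of \eqref{sys} shows that
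\begin{equation}\label{flat}
U^\ast(t)-U^\ast(0)\ \text{vanishes to infinite order at $t=0$ near }\supp b_1\cup\supp b_2 .
\end{equation}
The linearization of $\F$ at $U^\ast(t)$ is
\[
\Lin(e,\nu,\mu)=\big(i\Delta e-in^\ast e-i\nu E^\ast,\ \mu,\ \Delta\nu+2\Delta\re(\overline{E^\ast}e)\big).
\]

From now on $N$ is a large integer and $I\subset[-N^{-3},0]$. We write $u=O_\ast(\delta)$ if $|\partial_t^l\partial_x^\alpha u|\leq C_{l,\alpha}\delta N^{3l+|\alpha|}$ for all $l,\alpha$. This implies $u=O(\delta)$.

\begin{lem}\label{lem:lin}
There is an integer $C_1\geq3$ with the following property. Let $F:I\to\X$ vanish near the end points of $I$, and let $F=O_\ast(N^3\delta)$. Then there are $w:I\to\X$, a control $f^0$ supported over $\supp b$, and a function $g$ which is good for each $t$, such that
\[
\partial_tw-\Lin w=F+(-if^0,0,\Delta g)+O_\ast(\delta).
\]
The functions $w,f^0,g$ vanish near the end points of $I$ and have size $O_\ast(\delta N^{C_1})$.
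\end{lem}

\begin{proof}
\emph{The first two equations.} Let $\rho=|E^\ast|^2$ and $v=2\im(\nabla E^\ast/E^\ast)$. For $e=i\varphi E^\ast$ with real $\varphi$, the first component of $(\partial_t-\Lin)(e,\nu,\mu)$ is
\[
E^\ast\Big(\rho^{-1}\dv(\rho\nabla\varphi)+i(\partial_t\varphi+v\cdot\nabla\varphi+\nu)\Big).
\]
We put $-if^0=(c_1(t)+ic_2(t))\,bE^\ast$ with real $c_1,c_2$, and we define $\varphi,\nu,\mu$ by
\begin{gather*}
\dv(\rho\nabla\varphi)=\rho\big(\re(F_1/E^\ast)+c_1b\big),\qquad\textstyle\int\varphi=0,\\
\nu=\im(F_1/E^\ast)+c_2b-\partial_t\varphi-v\cdot\nabla\varphi,\qquad\mu=\partial_t\nu-F_2 .
\end{gather*}
Here $c_1$ is chosen to make the elliptic equation solvable, and $c_2$ to make the mean of $\nu$ zero. Since $\re(\overline{E^\ast}e)=0$, the function $w'=(e,\nu,\mu)$ satisfies
\[
(\partial_t-\Lin)w'=F-(if^0,0,G),\qquad G=F_3-\partial_t\mu+\Delta\nu .
\]
The function $G$ has mean zero.

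\emph{The bad frequencies of the third equation.} Let $H=\frac16\Delta^{-2}\Pi G$. For $\ell'\neq\ell$ choose a real vector $\theta_{\ell\ell'}$ which is orthogonal to $\xi^{\ell'}$ but not to $\xi^\ell$. The differential operator $P_\ell=\prod_{\ell'\neq\ell}\theta_{\ell\ell'}\cdot\nabla$ is invertible on the range of $\Pi_\ell$, and $\Pi_{\ell'}P_\ell=0$ for $\ell'\neq\ell$. Put
\[
W_\iota=\sum_{\ell=1}^JP_\ell\big(b_\iota P_\ell^{-1}\Pi_\ell H\big),\qquad\iota=1,2 .
\]
As $q\notin\mathbb R\xi^\ell$ and $b_\iota$ has mean one, we have $\Pi_\ell b_\iota\Pi_\ell=\Pi_\ell$. Hence $\Pi W_\iota=H$. Moreover $W_\iota$ is real, has mean zero and is supported in $\supp b_\iota$. With $W=W_1-W_2$ we define
\[
w''=\Big(E^\circ(\Delta W-i\partial_tW),\ (\partial_t^2+\Delta^2)W,\ \partial_t(\partial_t^2+\Delta^2)W\Big).
\]
Let $\Lin_0$ be the operator $\Lin$ at time $0$. Since $E^\circ$ is locally constant near the support of $W$, we obtain
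\[
(\partial_t-\Lin_0)w''=(0,0,G'),\qquad G'=(\partial_t^2-\Delta)(\partial_t^2+\Delta^2)W-2\Delta^2(W_1-4W_2).
\]
Now $\Pi W=0$, and so $\Pi G'=6\Delta^2H=\Pi G$. Therefore $g=\Delta^{-1}(G'-G)$ is good. We set $w=w'+w''$.

All operations above are local in time. They consist of a fixed number of derivatives, multiplications by fixed smooth functions, spatial averages, bounded Fourier multipliers and one uniformly elliptic equation with smooth coefficients. By elliptic regularity and Sobolev embedding, each of them maps $O_\ast(\delta)$ to $O_\ast(\delta N^C)$ with a fixed $C$. This determines $C_1$. Finally, \eqref{flat} and $|t|\leq N^{-3}$ give $(\Lin-\Lin_0)w''=O_\ast(\delta)$.
\end{proof}

\subsection{Reduction of the error}
We now replace the fictitious source $g$ by pulses. This reduces the distance to $U^\ast$ by a factor $N$ without raising its frequency scale.

\begin{lem}\label{lem:step}
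There is a constant $C$, independent of $M$, such that the following holds for every $M\geq1$ and all $N$ that are large in terms of $M$. Let $I=[t_0,t_1]\subset[-N^{-3},0]$ have length $\tau\geq N^{-3}/(2M)$. Let $w_0\in\X$ satisfy $w_0=O_\ast(\delta)$ with $0<\delta\leq N^{-C}$. Then there are a smooth $\wt U$ on $I$ and a control $f$ supported over $\supp b$ such that
\begin{gather}
\wt U(t_0)=U^\ast(t_0)+w_0,\qquad\wt U(t_1)=U^\ast(t_1)+w_1,\quad w_1\in\X,\quad w_1=O_\ast(\delta/N),\notag\\
|\partial_{t,x}^\alpha(\wt U-U^\ast)|+|\partial_{t,x}^\alpha f|\lesssim\delta^{1/2}N^{C(1+|\alpha|)},\qquad|\Res|_r\lesssim N^{C(r+1)-M}.\label{step}
\end{gather}
The implied constants may depend on $M$.
\end{lem}

\begin{proof}
Let $\zeta(t)=O_\ast(1)$ equal $1$ near $t_0$ and $0$ near $t_1$. We apply Lemma~\ref{lem:lin} to $F=-\zeta'w_0$ and add $\zeta w_0$ to its solution. This gives $w,f^0,g=O_\ast(\delta N^{C_1})$ with $w(t_0)=w_0$, $w(t_1)=0$ and
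\begin{equation}\label{weq}
\partial_tw-\Lin w=(-if^0,0,\Delta g)+O_\ast(N^2\delta).
\end{equation}

\emph{Choice of the pulses.} Put
\[
P=N^{C_1+2d+3},\qquad\lambda=P^2,\qquad\gamma=\delta N^{C_1}/P,
\]
and divide $I$ into $P$ subintervals $I'$ of equal length. For each $I'$ and each pair $\pm\xi$ of good frequencies with $|\xi|\leq N^2$, we place in $I'$ one pulse with frequency $\xi$ and
\[
c=2\int_{I'}\hat g(t,\xi)\dd t .
\]
Each $I'$ receives $\lesssim N^{2d}$ pulses, so $L\lesssim PN^{2d}$. For large $N$ the windows can be chosen disjoint and interior to $I'$, since $N^{2d}/\lambda\ll\tau/P$. For every $S$ we have
\begin{equation}\label{ghat}
|\hat g(t,\xi)|\leq C_S\,\delta N^{C_1}(1+|\xi|/N)^{-S}.
\end{equation}
Thus $|c|\leq2C_S\gamma(1+|\xi|/N)^{-S}$, and the amplitudes in \eqref{pulse} satisfy $a=O(\gamma^{1/2})$. We take $C\geq2C_1+2d+3$. Then $\gamma LN^2\lesssim\delta P/N\leq1$, so \eqref{par} holds.

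\emph{Quadrature error.} Let $D(t)=\int_{t_0}^t(\I-g)\dd t'$. We claim that
\begin{equation}\label{D}
\Delta D=O(\delta/N).
\end{equation}
At the end points of the subintervals, \eqref{flu} shows that $-D$ is, up to a constant, the integral of the part of $g$ with $|\xi|>N^2$. By \eqref{ghat} this part is smaller than $\delta$ times any negative power of $N$, together with its spatial derivatives. Within one subinterval $\partial_x^\alpha D$ changes by $\lesssim\gamma N^{2d+|\alpha|}$. Finally $\partial_tD=O(\lambda\gamma)$. Since $\gamma N^{2d+2}=\delta/N$, this proves \eqref{D}.

\emph{Conclusion.} Let $V=U^\ast+w+(0,0,\Delta D)$, so that $V=O(1)$. The quadratic part of $\F(U^\ast+w)$ has size $O(N^{2+2C_1}\delta^2)=O(N^2\delta)$. By \eqref{weq} and \eqref{D} we get
\[
\partial_tV-\F(V)-(-if^0,0,\Delta\I)=O(N^2\delta).
\]
As $\tau\leq N^{-3}$, hypothesis \eqref{hyp} holds with $\eta=\delta/N$. We apply Lemma~\ref{lem:train} with $p=M$. Here $\eta'\lesssim\delta/N$ and $\varrho\lesssim1/N$. The oscillating terms vanish at $t_0$ and $t_1$, and $V(t_1)=U^\ast(t_1)+O(\delta/N)$. This gives the assertions at the end points. The quantities $\lambda$, $|k|$ and $\kappa\delta^{-1/2}$ are bounded by fixed powers of $N$, independent of $M$. After enlarging $C$, properties (1)--(3) of Lemma~\ref{lem:train} give \eqref{step}.
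\end{proof}

Because $C$ does not depend on $M$, the step can be repeated at the same frequency until the error is smaller than every power of $1/N$.

\begin{lem}\label{lem:stage}
There is an integer $C\geq1$ such that the following holds for all large $N$. Let $t_0=-N^{-3}$ and $t_0/2\leq t_1<0$. Let $w_0\in\X$ be a trigonometric polynomial with spectrum in $|\xi|\leq N$, and let $\delta=\|w_0\|_{L^\infty}\leq N^{-C}$. Then there are a continuous, piecewise smooth $\wt U$ on $[t_0,t_1]$ with $\wt U(t_0)=U^\ast(t_0)+w_0$, and a control $f$ supported over $\supp b$, such that for all $\alpha,r,p$,
\begin{align}
|\partial_{t,x}^\alpha(\wt U-U^\ast)|+|\partial_{t,x}^\alpha f|&\leq C_\alpha\,\delta^{1/2}N^{C(1+|\alpha|)},\label{st1}\\
|\wt U(t_1)-U^\ast(t_1)|_r+\int_{t_0}^{t_1}|\Res|_r\dd t&\leq C_{r,p}\,N^{-p}.\label{st2}
\end{align}
The constants are independent of $N$, $t_1$ and $w_0$.
\end{lem}

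\begin{proof}
We may assume that $\delta>0$. By Bernstein's inequality $w_0=O_\ast(\delta)$ with absolute constants. Fix $M$, divide the interval into $M$ equal parts, and apply Lemma~\ref{lem:step} on them successively, with $\delta,\delta/N,\dots,\delta/N^{M-1}$. This yields \eqref{st1} and bounds the left-hand side of \eqref{st2} by $N^{C(r+1)-M}$, both up to constants which depend on $M$.

Choose an increasing sequence $N(M)$ such that, for $N\geq N(M)$, this construction is possible and its constants for $|\alpha|,r\leq M$ are at most $N$. For $N(M)\leq N<N(M+1)$ we use the construction with index $M$, and we replace $C$ by $C+1$. For given $\alpha,r,p$, the asserted estimates then hold with constant one for all large $M$. The finitely many other values of $M$ concern a bounded range of $N$ and are absorbed in $C_\alpha$ and $C_{r,p}$.
\end{proof}

\subsection{Convergence of the iteration}

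\begin{prop}\label{prop:loc}
There are $r_1$ and $\beta$ such that the following holds for all large integers $N_0$. If $U^0\in\X$ and $|U^0-U^\ast(-N_0^{-3})|_{r_1}\leq N_0^{-\beta}$, then there is a trajectory on $[-N_0^{-3},0]$ from $U^0$ to $U^\ast(0)$.
\end{prop}

\begin{proof}
With $C$ from Lemma~\ref{lem:stage} we set
\[
\beta=2C(r_0+3)+1,\qquad r_1=2(r_0+16C\beta+1),\qquad N_{j+1}=N_j^{16C},\qquad t_j=-N_j^{-3}.
\]
We construct the solution $U$ successively on the intervals $[t_j,t_{j+1}]$, in such a way that $w_j=U(t_j)-U^\ast(t_j)$ satisfies
\begin{equation}\label{ind}
|w_j|_{r_0}\leq N_j^{-\beta},\qquad|w_j|_{r_1}\leq N_j^{r_1/2}.
\end{equation}
This holds for $j=0$.

\emph{One step.} Assume \eqref{ind}. We apply Lemma~\ref{lem:stage} with $N=N_j$ to the part of $w_j$ with frequencies $|\xi|\leq N_j$. Its supremum norm is $\delta_j\lesssim|w_j|_{r_0}$, so $\delta_j\leq N_j^{-2C(r_0+3)}$ if $N_0$ is large. We then apply Lemma~\ref{lem:stab} with $h=1$ to the resulting $\wt U$ and the initial state $U(t_j)$. By \eqref{st1} we have $B_{r_0}\lesssim1$ and $B_r\lesssim N_j^{4Cr}$. By \eqref{st2}, for all $r\geq r_0$ and all $p$,
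\[
\varepsilon_{r_0}\lesssim N_j^{r_0-r}|w_j|_r+N_j^{-p},\qquad\varepsilon_r\lesssim|w_j|_r+1 .
\]
In particular $\varepsilon_{r_0}\leq\varepsilon_\ast$ if $N_0$ is large. So $U$ exists on $[t_j,t_{j+1}]$, and on this interval
\begin{align}
\sup_t|U-\wt U|_{r_0}+|w_{j+1}|_{r_0}&\leq C_{r,p}\big(N_j^{r_0-r}|w_j|_r+N_j^{-p}\big),\label{low}\\
\sup_t|U-\wt U|_r+|w_{j+1}|_r&\leq C_r\big(|w_j|_r+N_{j+1}^{r/4}\big),\label{high}
\end{align}
with constants independent of $j$ and $N_0$. Take $r=r_1$ and $p=16C\beta+1$. Then $|w_{j+1}|_{r_0}\lesssim N_j^{-1}N_{j+1}^{-\beta}$ and $|w_{j+1}|_{r_1}\lesssim N_{j+1}^{r_1/4}$. For large $N_0$ this gives \eqref{ind} for $j+1$.

\emph{Smoothness at the final time.} Fix $r\geq r_0$. As soon as $2C_r\leq N_{j+1}^{r/4}$, estimate \eqref{high} propagates any bound $|w_j|_r\leq D_rN_j^{r/2}$ with $D_r\geq1$. Such a bound therefore holds for all $j$, with a suitable $D_r$. Since $r$ and $p$ are arbitrary in \eqref{low}, the left-hand side of \eqref{low} decays faster than every power of $1/N_j$. Hence so does $\delta_j$.

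By \eqref{high}, the norm $|U-\wt U|_r$ grows at most like a power of $N_j$. Interpolation with \eqref{low} shows that it tends to zero for every $r$. By \eqref{st1}, all derivatives of $\wt U-U^\ast$ and of $f$ tend to zero as well. Thus $f$ extends to a control on $[t_0,0]$, and $U(t)\to U^\ast(0)$ in $C^\infty$ as $t\to0$. By \eqref{sys}, $U$ is smooth on the closed interval.
\end{proof}

\section{The controllability theorem}

We return to \eqref{zak} without normalizing the mean of $n$.

\begin{thm}[Global exact controllability]\label{thm:main}
Let $d\geq2$, let $\omega\subset\T^d$ be open and nonempty, and let $T>0$. Let $(E^0,n^0,m^0)$ and $(E^T,n^T,m^T)$ be triples of smooth functions on $\T^d$ whose second and third components are real and satisfy
\begin{equation}\label{comp}
\int_{\T^d}m^T=\int_{\T^d}m^0,\qquad\int_{\T^d}n^T=\int_{\T^d}n^0+T\int_{\T^d}m^0 .
\end{equation}
Then there is $f\in C_c^\infty((0,T)\times\omega)$ such that the unique smooth solution of \eqref{zak} with $(E,n,\partial_tn)(0)=(E^0,n^0,m^0)$ exists on $[0,T]$ and satisfies
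\[
(E,n,\partial_tn)(T)=(E^T,n^T,m^T).
\]
Conversely, \eqref{comp} is necessary for such a control to exist.
\end{thm}

\begin{proof}
Integrating the wave equation over $\T^d$ shows that \eqref{comp} is necessary. If \eqref{comp} holds, the normalization of Section~2 turns the two triples into states $U^0,U^T\in\X$.

Every $U\in\X$ can be steered exactly to $U^\ast(0)$ in time at most $T/5$, by a control which vanishes near the initial time. Indeed, we first let $U$ evolve without control for a short time. We then choose $N_0$ large and use Proposition~\ref{prop:app} to enter the neighbourhood of $U^\ast(-N_0^{-3})$ from Proposition~\ref{prop:loc}. That proposition takes us to $U^\ast(0)$.

We apply this to $U^0$, to $0$ and to $\mathcal SU^T$. Since $\mathcal SU^\ast(0)=U^\ast(0)$, the time reversal \eqref{rev} provides trajectories from $U^\ast(0)$ to $0$ and to $U^T$. The chain
\[
U^0\longrightarrow U^\ast(0)\longrightarrow0\longrightarrow U^\ast(0)\longrightarrow U^T
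\]
takes time at most $4T/5$. We spend the remaining time at the equilibrium $0$. The concatenated control vanishes near $t=0$ and $t=T$.
\end{proof}

\begin{rem}[Trapped rays]
If $\omega$ is a small ball, there is a slab of $\T^d$ which avoids $\omega$, and sound waves can travel along this slab forever. A plane wave which crosses the slab does not reach $\omega$ before a fixed positive time. Theorem~\ref{thm:main} shows that a source in the Schr\"odinger equation removes both kinds of waves in arbitrarily small time. A source placed in $\omega$ in the linear wave equation cannot do this. The theorem also applies to data whose uncontrolled solution blows up before time $T$.
\end{rem}

\begin{rem}[Open questions]
Our proof requires smooth states, and it gives no bound on the size of the control because Proposition~\ref{prop:app} is not quantitative. It also uses $d\geq2$ in an essential way: on the circle there are no good frequencies. Whether Theorem~\ref{thm:main} holds for $d=1$ remains open.
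\end{rem}

\end{document}
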